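# Composition multiplicities of Kac modules for GL(m|n) in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brundan computed the composition multiplicities of the Kac modules of $\mathfrak{gl}(m|n)$ over $\mathbb C$ from a canonical basis for $\mathfrak{gl}_\infty$. We compute them for $GL(m|n)$ in characteristic $p$, for all dominant weights, from Lusztig's canonical basis for $\widehat{\mathfrak{sl}}_p$, provided $p$ exceeds a bound depending only on $m$ and $n$. This is an analogue of Lusztig's character formula for $GL(m|n)$. We also determine all tilting characters for every $p>m+n$ in terms of level two Hecke algebras.

## 1. Introduction

### Previous results

Over $\mathbb C$, the finite-dimensional irreducible characters of $\mathfrak{gl}(m|n)$ were found by Serganova [Se]. Brundan [Br] identified the tilting characters with a canonical basis and deduced the composition multiplicities of Kac modules. Brundan and Stroppel [BS] later described the whole category. Brundan's conjecture for category $\mathcal O$ was proved in [CLW] and [BLW].

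In characteristic $p$ the best results I know are the following.

- There are an odd reflection algorithm [BKu], a Steinberg tensor product theorem [Ku1], translation functors and crystals [Ku2], and a theory of good filtrations [Zu].
- The irreducible Kac modules are classified [Ma, Zh2, Sh].
- Zhang [Zh1] proposed an extension of Lusztig's conjecture, phrased through the quantum supergroup. He deduced it from the ordinary conjecture for $p$-typical weights.
- Utiralova [Ut] proved an analogue of Brundan's theorem for different groups, namely $GL(L_m\oplus L_n)$ in the Verlinde category.
- Work of Donkin [Do] and Brundan–Kujawa [BKu] reduces irreducible polynomial characters of degree $d$ to those of $GL_d$. The degrees needed grow with $p$, so the theorem of Andersen, Jantzen and Soergel [AJS] for fixed rank and large $p$ does not apply.

The results below hold for all $m,n$ and every degree of atypicality.

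### Notation

Let $m,n\ge1$ and $h=\max(m,n)$. Let $k$ be algebraically closed of characteristic $p>m+n$. Put $G=GL(m|n)$ and $G_0=GL_m\times GL_n$. Write $\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$ for the Lie superalgebra and $V=V_+\oplus V_-$ for the natural module, with $V_+$ even.

A *$G$-module* means a finite-dimensional supermodule in which vectors of weight $\lambda$ have parity $\lambda_{m+1}+\dots+\lambda_{m+n}$. Up to parity shift, this loses no indecomposable supermodule.

Let $X^+\subset\bigoplus_{i=1}^{m+n}\mathbb Z\varepsilon_i$ be the set of dominant weights. Let $W$, $w_0$, $\rho_0$ be the Weyl group, longest element and half sum of positive roots of $G_0$, and set $w\cdot\mu=w(\mu+\rho_0)-\rho_0$. Put
$$\omega_+=\sum_{i\le m}\varepsilon_i,\qquad \omega_-=\sum_{i>m}\varepsilon_i,\qquad \beta=n\omega_+-m\omega_-,\qquad \chi=(n+1)\omega_+ .$$
Let $\|\mu\|$ be the maximum of $\mu_i-\mu_j$ over pairs $i,j$ that are both $\le m$ or both $>m$.

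For $\lambda\in X^+$, write $\Delta_0(\lambda),\nabla_0(\lambda),L_0(\lambda),T_0(\lambda)$ for the Weyl, induced, simple and tilting $G_0$-modules. The **Kac module** $\Delta(\lambda)=\bigwedge\mathfrak g_{-1}\otimes\Delta_0(\lambda)$ is induced from $\Delta_0(\lambda)$, with $\mathfrak g_1$ acting as zero. It has the same character as over $\mathbb C$, and it has a simple head $L(\lambda)$.

**The canonical basis.** Let $Y_d$ be the set of $\lambda\in X^+$ such that $\lambda-\chi$ has nonnegative entries with sum $d$, and let $Y=\bigcup_d Y_d$. View $\lambda\in Y$ as the bipartition whose first component has *rows* $\lambda_i-n-1$ ($i\le m$) and whose second has *columns* $\lambda_{m+j}$. The box in row $r$ and column $s$ has residue $n+1+s-r$ in the first component and $-m+s-r$ in the second, modulo $p$.

Let $\mathcal E=\bigoplus_{\lambda\in Y}\mathbb Zv_\lambda$. Let $f_c$ act on $\mathcal E$ by adding a box of residue $c$ in all ways that stay in $Y$. Then $\mathcal E$ is a module for $U^-(\widehat{\mathfrak{sl}}_p)$, being a quotient of the level two Fock space. Let $\mathbf B$ be Lusztig's canonical basis of $U^-(\widehat{\mathfrak{sl}}_p)$, specialised at $1$.

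**The weight $\hat\lambda$.** Define $\lambda^\flat$ by $L(\lambda)^{\mathfrak g_{-1}}\cong L_0(\lambda^\flat)$. It is computed by odd reflections [BKu, §4]. Start with $\nu=\lambda$. For $i=m,\dots,1$ and, for each $i$, for $j=1,\dots,n$, subtract $\varepsilon_i-\varepsilon_{m+j}$ from $\nu$ whenever $p\nmid\nu_i+\nu_{m+j}$. The final $\nu$ is $\lambda^\flat$.

Call $\lambda\in X^+$ *restricted* if $\lambda_i-\lambda_{i+1}<p$ for $i\ne m$. For such $\lambda$ put
$$\hat\lambda=2(p-1)\rho_0+w_0\lambda^\flat+\beta .$$
Let $X_1$ be the set of restricted $\lambda$ with
$$(m+1)n<\hat\lambda_m\le(m+1)n+p,\qquad 0\le\hat\lambda_{m+n}<p .$$
Adding $p\omega_\pm$ to $\lambda$ adds $p\omega_\pm$ to $\hat\lambda$. So every dominant weight is uniquely $\lambda+p\nu$ with $\lambda\in X_1$ and $\nu\in X^+$.

### New results

**Theorem A.** *There is a constant $p_0(m,n)$ such that the following holds for $p\ge p_0$ and $\lambda\in X_1$. There is a unique $b\in\mathbf B$ such that $bv_\chi$ equals $v_{\hat\lambda}$ plus terms lower in the dominance order. Write $bv_\chi=\sum_\mu u_{\mu,\lambda}v_\mu$, and put $u_{\mu,\lambda}=0$ for $\mu\notin Y$.*

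1. *For $\mu\in X^+$ with $\|\mu\|\le p(p-3h)$,*
$$[\Delta(\mu):L(\lambda)]=u_{\mu,\lambda}.$$
2. *For all $\mu,\nu\in X^+$,*
$$[\Delta(\mu):L(\lambda+p\nu)]=\sum_{\xi\in X^+}\Big(\sum_{w\in W}\sum_\gamma \operatorname{sgn}(w)\,\dim\Delta_0(\xi)_\gamma\;u_{w\cdot\mu-p\gamma,\lambda}\Big)\,[\Delta_0(\xi):L_0(\nu)].$$

The sum over $\xi$ is finite. For large $p$, the numbers $[\Delta_0(\xi):L_0(\nu)]$ are known by [AJS] and Steinberg's theorem. The $u_{\mu,\lambda}$ are values of ordinary affine parabolic Kazhdan–Lusztig polynomials [Ug]. Inverting the decomposition matrix therefore gives every irreducible character of $G$.

For smaller primes, let $K=\Delta(\chi)$. Let $H_d$ be the degenerate affine Hecke algebra of $\mathfrak S_d$ over $k$, modulo $(x_1-n-1)(x_1+m)$. Write $S^\mu$ for its Specht modules.

**Theorem B.** *Let $p>m+n$.*

1. *The natural map $H_d\to\operatorname{End}_G(K\otimes V^{\otimes d})$ is surjective for all $d$.*
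2. *Each indecomposable tilting module $T(\lambda)$, tensored with a suitable one-dimensional module, is a summand of some $K\otimes V^{\otimes d}$. If $p>mn$, $\lambda\in Y_d$ and $\lambda_m>(m+1)n$, then $T(\lambda)$ itself is a summand of $K\otimes V^{\otimes d}$.*
3. *There is a bijection $T(\lambda)\mapsto D_\lambda$ from the indecomposable summands of $K\otimes V^{\otimes d}$ to the simple $H_d$-modules occurring in some $S^\mu$ with $\mu\in Y_d$. It satisfies $(T(\lambda):\Delta(\mu))=[S^\mu:D_\lambda]$ for $\mu\in Y_d$, and no other $\Delta(\mu)$ occurs.*
4. *For $p\ge5h$, both formulas of Theorem A hold with $(T(\hat\lambda):\Delta(\mu))$ in place of $u_{\mu,\lambda}$.*

Part 1 is a modular version of the Schur–Weyl duality of [BS]. By contrast, for odd $p\le m+n$ the map $k\mathfrak S_d\to\operatorname{End}_G(V^{\otimes d})$ fails to be surjective for some $d$ [CEKO]. The numbers in part 3 are given by $p$-Kazhdan–Lusztig polynomials [EL], so this part is a super analogue of the tilting character formula of [RW].

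To pass from Theorem B to Theorem A we must control Hecke algebras whose rank and quantum characteristic both grow with $p$. Let $R^\Lambda(\alpha)$ be the cyclotomic Khovanov–Lauda–Rouquier (KLR) algebra of type $A^{(1)}_{e-1}$.

**Theorem C.** *For all $\ell,B$ there is a constant $p_1(\ell,B)$ with the following property. Let $e\ge3$ be arbitrary, let $\Lambda$ have level $\ell$, and suppose every simple root has coefficient at most $B$ in $\alpha$. Then every simple $R^\Lambda_{\mathbb Q}(\alpha)$-module stays simple on reduction to any field of characteristic $p\ge p_1$.*

The point is that $p_1$ does not depend on $e$, so we may take $e=p$. For example, James's conjecture holds for the principal block of $\mathfrak S_{wp}$ whenever $p\ge p_1(1,w)$. See [Sp] for the cases of that conjecture known previously.

I give no numerical values for $p_0$ or $p_1$. In view of Williamson's examples [Wi], they should not be expected to be small.

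## 2. Tilting modules

We use the decomposition $\operatorname{Dist}(G)=\bigwedge\mathfrak g_{-1}\otimes\operatorname{Dist}(G_0)\otimes\bigwedge\mathfrak g_1$ from [BKu]. Grade each module by $\deg\lambda=\lambda_1+\dots+\lambda_m$.

The Frobenius twist $N^{[1]}$ of a $G_0$-module $N$ is a $G$-module on which $\mathfrak g$ acts as zero, and all such $G$-modules arise this way. In particular, each $\eta\in p\mathbb Z\omega_++p\mathbb Z\omega_-$ gives a one-dimensional $G$-module, also written $\eta$.

Let $\tau$ be the character-preserving duality given by the supertranspose, and let $\nabla(\lambda)=\Delta(\lambda)^\tau$. The standard highest weight properties hold (see [Zu]):
$$\dim\operatorname{Hom}_G(\Delta(\lambda),\nabla(\mu))=\delta_{\lambda\mu},\qquad \operatorname{Ext}^1_G(\Delta(\lambda),\nabla(\mu))=0. \tag{2.1}$$

A module $M$ has a $\Delta$-filtration if and only if it is free over $\bigwedge\mathfrak g_{-1}$ and $M/\mathfrak g_{-1}M$ has a Weyl filtration. Necessity is clear. For sufficiency, the module induced from the top degree part of $M$ embeds in $M$ with free cokernel, and we induct. Dually, $M$ has a $\nabla$-filtration if and only if it is free over $\bigwedge\mathfrak g_1$ and $M^{\mathfrak g_1}$ has a good filtration. Both properties therefore pass to summands.

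A module with both filtrations is *tilting*. By the tensor identity, tensoring with $V$ or $V^*$ preserves tilting modules.

In a weight of $\bigwedge\mathfrak g_{\pm1}$, the first $m$ entries differ by at most $n$ and the last $n$ by at most $m$. Since $p>m+n$, the linkage principle shows that $\bigwedge\mathfrak g_{\pm1}$ is a sum of simple Weyl modules for $G_0$. By the criteria above,
$$I(N)=\operatorname{Dist}(G)\otimes_{\operatorname{Dist}(G_0)}N$$
has a $\Delta$-filtration if $N$ has a Weyl filtration, and is tilting if $N$ is tilting.

Let $T(\lambda)$ be the indecomposable summand of $I(T_0(\lambda-\beta))$ containing the line of weight $\lambda$. All its weights are $\le\lambda$. So $\Delta(\lambda)$ embeds in it with $\Delta$-filtered cokernel, and it maps onto $\nabla(\lambda)$ with $\nabla$-filtered kernel.

**Lemma 2.1.** *If $T$ is tilting and some composite $\Delta(\lambda)\to T\to\nabla(\lambda)$ is nonzero, then $T(\lambda)$ is a summand of $T$. This applies whenever $\lambda$ is a maximal weight of $T$.*

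*Proof.* By (2.1), the first map extends to $T(\lambda)\to T$ and the second lifts to $T\to T(\lambda)$. The composite of these is nonzero on the line of weight $\lambda$, so it is an automorphism by Fitting's lemma. If $\lambda$ is maximal, the two maps come from a vector in $T_\lambda$ and a functional that is nonzero on it. ∎

Thus the $T(\lambda)$ are all the indecomposable tilting modules, and $T(\lambda)^\tau\cong T(\lambda)$.

Attach to $\lambda$ the integers
$$a_i=\lambda_i+1-i\quad(1\le i\le m),\qquad b_j=j-m-\lambda_{m+j}\quad(1\le j\le n).$$
Dominance means $a_1>\dots>a_m$ and $b_1<\dots<b_n$. Call $\lambda$ *typical* if $a_i\not\equiv b_j \pmod p$ for all $i,j$.

Let $X^{\rm up}$ and $X^{\rm dn}$ be the products of all matrix units in $\mathfrak g_1$ and $\mathfrak g_{-1}$ respectively. The element $Z=X^{\rm up}X^{\rm dn}$ is $G_0$-invariant, and $Z\in z+\mathfrak g_{-1}U(\mathfrak g)\mathfrak g_1$ for some $z\in U(\mathfrak g_0)$. Kac's formula, valid over $\mathbb Z$ (see [Kac, Zh2]), says:
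$$z\text{ acts on a }G_0\text{-highest weight vector of weight }\lambda\text{ by }\pm\prod_{i,j}(a_i-b_j). \tag{2.2}$$

Put $o=n-m+1$. For $\lambda=\chi$, the $b$'s are $o-n,\dots,o-1$ and the $a$'s are $o+1,\dots,o+m$. So $\chi$ is typical.

The module $K=\Delta(\chi)$ is free of rank one over $\bigwedge\mathfrak g_{-1}$ on a vector $v^+$. Every nonzero submodule contains $v^-=X^{\rm dn}v^+$, and hence contains $v^+$ by (2.2). So $K$ is simple, hence self-dual and tilting. It is also free of rank one over $\bigwedge\mathfrak g_1$ on $v^-$.

## 3. Schur–Weyl duality: proof of Theorem B(1)–(3)

### Translation functors

Let $\Omega=\sum(-1)^{\bar j}e_{ij}\otimes e_{ji}$, where $\bar j=1$ exactly when $j>m$. As in [BS], the degenerate affine Hecke algebra acts on $M\otimes V^{\otimes d}$. The group $\mathfrak S_d$ permutes the factors, and $x_r$ acts by $\Omega$ between $M\otimes V^{\otimes(r-1)}$ and the next factor.

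Let $F_cM$ be the generalised $c$-eigenspace of $\Omega$ on $M\otimes V$. For a word $\mathbf i=(i_1,\dots,i_d)$ put $F_{\mathbf i}=F_{i_d}\cdots F_{i_1}$. These functors commute with tensoring by the modules $\eta$.

The module $\Delta(\lambda)\otimes V$ is filtered by the $\Delta(\lambda+\varepsilon_i)$ with $\lambda+\varepsilon_i$ dominant. Expressing $\Omega$ through the Casimir element shows that it preserves this filtration. It acts on the factors by $a_i$ for $i\le m$ and by $b_j-1$ for $i=m+j$. This gives the following rule (compare [Ku2]).

> **(3.1)** $F_c\Delta(\lambda)$ has one $\Delta$-factor for each dominant weight obtained by raising an $a_i\equiv c$ by one or lowering a $b_j\equiv c+1$ by one.

On $Y$, this is the operator $f_c$. On the two factors of $K\otimes V$, $x_1$ acts by $n+1$ and $-m$. So $H_d$ acts on $K\otimes V^{\otimes d}$.

**Lemma 3.1.** *There is a word $\mathbf u$ of length $np$ with $F_{\mathbf u}K\cong\Delta(\chi+p\omega_-)$. Omitting its last letter gives $\Delta(\chi+p\omega_--\varepsilon_{m+n})$. Similarly, some word gives $\Delta(\chi+p\omega_+-\varepsilon_m)$.*

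*Proof.* Let $\mathbf u$ consist of $n$ rounds, each equal to
$$(o-n-1,\,o-n-2,\,\dots,\,o-p)\ \text{ followed by }\ (o-n,\,o-n+1,\,\dots,\,o-1).$$
We claim that after $r$ rounds there is exactly one $\Delta$-factor, that its $a$'s are those of $\chi$, and that its $b$'s are
$$\{o-p-r,\dots,o-p-1\}\cup\{o-n,\dots,o-r-1\}.$$
Assume this for some $r<n$ and apply (3.1).

In the first part of the next round, the only $b$ that can move is the one starting at $o-n$. No $a$ can move before $a_1$ does, and $a_1$ can move only at the letter congruent to $o+m$.

Suppose $a_1$ moves. Then the travelling $b$ stays at residue $o+m+1$ for the rest of this part. The next letters must move $a_2,\dots,a_m$. The last letter is congruent to $o$ and has nothing to move, so this branch contributes no factor.

Hence every letter of the first part moves the travelling $b$, which arrives at $o-p$. In the second part no $a$ can move. Its letters lower each of the other $b$'s once and finally lower the travelling $b$ to $o-p-1$. This proves the claim.

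The last letter of $\mathbf u$ moves $b_n$, which gives the second assertion. The third follows by the reflection $x\mapsto2o-x$, which exchanges the roles of the $a$'s and $b$'s in (3.1). ∎

### Proof of B(1)

For $\varphi\in\operatorname{Hom}_G(K\otimes M,K\otimes M')$, define $\varphi^\pm\in\operatorname{Hom}_{G_0}(M,M')$ by
$$\varphi(v^\pm\otimes w)=v^\pm\otimes\varphi^\pm(w)+(\text{terms in other degrees of }K).$$

**Step 1: both maps $\varphi\mapsto\varphi^\pm$ are injective.** The space $v^+\otimes M$ generates $K\otimes M$ over $\mathfrak g_{-1}$. So if $\varphi^+=0$, the image of $\varphi$ lies in $\mathfrak g_{-1}K\otimes M'$. A nonzero image would contain a nonzero vector killed by $\mathfrak g_1$. The component of that vector of highest $K$-degree lies in $K^{\mathfrak g_1}\otimes M'=v^+\otimes M'$, a contradiction. The argument for $\varphi^-$ is symmetric.

Let $\mathcal H_d$ be the image of $H_d$, and let $\mathcal H_d^+=\{\varphi^+:\varphi\in\mathcal H_d\}$. This is an $\mathfrak S_d$-subbimodule of $\operatorname{End}_{G_0}(V^{\otimes d})$. By Step 1, it suffices to show that it is everything.

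Let $\theta:V\to V$ be the projection onto $V_-$. Classical Schur–Weyl duality holds in every characteristic [dCP]. Applied to $GL_m$ and $GL_n$, it shows that the operators $\theta^{\otimes r}\otimes1^{\otimes(d-r)}$ generate $\operatorname{End}_{G_0}(V^{\otimes d})$ as a bimodule. Since $\mathcal H_r\otimes1\subset\mathcal H_{r+1}$, we need only prove $\theta^{\otimes r}\in\mathcal H_r^+$ for all $r\geq 1$.

**Step 2: the partial supertrace over the last factor maps $\mathcal H_d$ into $\mathcal H_{d-1}$.** Let $\Omega_r$ be $\Omega$ acting on $K$ and the $r$-th copy of $V$. Then $x_r-\Omega_r\in k\mathfrak S_d$ and $\sigma\Omega_r\sigma^{-1}=\Omega_{\sigma(r)}$. So the elements $\Omega_1^{l_1}\cdots\Omega_d^{l_d}\sigma$ span $\mathcal H_d$.

If $\sigma(d)=d$, such an element lies in $\mathcal H_{d-1}\Omega_d^{l_d}$. Otherwise it lies in $\mathcal H_{d-1}\,(d-1,d)\,\mathcal H_{d-1}$. The partial supertrace of the transposition is $1$. That of $\Omega_d^l$ is an endomorphism of $K$, hence a scalar. This proves Step 2.

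Partial supertraces commute with $\varphi\mapsto\varphi^+$. So they also map $\mathcal H_d^+$ into $\mathcal H_{d-1}^+$.

**Step 3: maps factoring through a determinant.** Take $s\ge1$, $d=snp$ and $\eta=sp\omega_-$. By Lemma 3.1, $F_{\mathbf u^s}K\cong K\otimes\eta$. The projection onto this summand is a polynomial in the $x_r$. So there are maps
$$\pi:K\otimes V^{\otimes d}\to K\otimes\eta,\qquad \iota:K\otimes\eta\to K\otimes V^{\otimes d}$$
with $\pi\iota=1$ and $\iota\pi\in\mathcal H_d$.

The module $\eta$ has degree $0$, while $V^{\otimes d}$ has nonnegative degrees and its degree $0$ part is $V_-^{\otimes d}$. Therefore
$$\pi(v^+\otimes V^{\otimes d})\subset v^+\otimes\eta,\qquad \iota(v^-\otimes\eta)\subset v^-\otimes V_-^{\otimes d}.$$
It follows that $(\iota\pi)^+=\iota^+\pi^+$ and $\pi^-\iota^-=1$.

Any $\phi\in\operatorname{Hom}_{G_0}(V^{\otimes d},\eta)$ vanishes in positive degrees and equals $\pi^-\circ(\iota^-\phi)$. On $V_-^{\otimes d}$, the map $\iota^-\phi$ is given by an element of $k\mathfrak S_d$, by classical duality. Hence $\pi^-k\mathfrak S_d=\operatorname{Hom}_{G_0}(V^{\otimes d},\eta)$.

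By Step 1, $\dim\pi^+k\mathfrak S_d=\dim\pi k\mathfrak S_d=\dim\pi^-k\mathfrak S_d$. So $\pi^+$ also generates $\operatorname{Hom}_{G_0}(V^{\otimes d},\eta)$. In the same way $\iota^+$ generates $\operatorname{Hom}_{G_0}(\eta,V^{\otimes d})$. Since $\iota^+\pi^+\in\mathcal H_d^+$, every composite of $G_0$-maps $V^{\otimes d}\to\eta\to V^{\otimes d}$ lies in $\mathcal H_d^+$.

**Step 4.** Let $A$ be the $G_0$-projection of $V^{\otimes n}$ onto the determinant line in $V_-^{\otimes n}$. It exists because $n<p$. By Step 3, $A^{\otimes sp}\in\mathcal H_d^+$.

The supertrace of $A$ is $\pm1$. Its partial supertrace over $n-1$ factors is a multiple of $\theta$, and this multiple is therefore nonzero. Choose $sp\ge r$. Trace out $n-1$ factors in each of $r$ copies of $A$, and all factors in the other copies. By Step 2, $\theta^{\otimes r}\in\mathcal H_r^+$. ∎

### Proof of B(2)

Let $\mathcal T$ be the class of summands of direct sums of modules $K\otimes V^{\otimes d}\otimes\eta$. The $\Delta$-factors of $K\otimes V^*$ are $\Delta(\chi-\varepsilon_m)$ and $\Delta(\chi-\varepsilon_{m+n})$. Both lie in $\mathcal T$ by Lemma 3.1. They are therefore tilting, and $K\otimes V^*$ is their direct sum. So $\mathcal T$ is stable under tensoring with $V$ and $V^*$.

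For $i\le m$ and $j\le n$, the super powers $\bigwedge^iV$ and $S^jV^*$ are summands of tensor powers. Their highest weights are $\varepsilon_1+\dots+\varepsilon_i$ and $-(\varepsilon_{m+n-j+1}+\dots+\varepsilon_{m+n})$. For a suitable $\eta$, the weight $\lambda-\chi-\eta$ is a sum of such weights. Lemma 2.1 gives $T(\lambda)\in\mathcal T$, which is the first assertion.

Next suppose $\lambda\in Y_d$ is typical, and let $T=K\otimes V^{\otimes d}$. As a $G_0$-module, $\bar T=T/\mathfrak g_{-1}T$ is $kv^+\otimes V^{\otimes d}$. Products of exterior powers of $V_+$ and $V_-$ show that $T_0(\lambda)$ is a summand of $\bar T$.

The element $Z$ kills $\mathfrak g_{-1}T$ and has image in $T^{\mathfrak g_1}$. So it defines a $G_0$-map $\bar T\to T^{\mathfrak g_1}$, whose composite with $T^{\mathfrak g_1}\to\bar T$ is the action of $z$. By Frobenius reciprocity, the maps
$$\Delta_0(\lambda)\to T_0(\lambda)\to\bar T\to T^{\mathfrak g_1},\qquad \bar T\to T_0(\lambda)\to\nabla_0(\lambda)$$
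give maps $\Delta(\lambda)\to T\to\nabla(\lambda)$. Their composite is nonzero by (2.2). By Lemma 2.1, $T(\lambda)$ is a summand of $T$.

Finally let $p>mn$, $\lambda\in Y_d$ and $\lambda_m>(m+1)n$. Consider the weights
$$\lambda'=\chi+s\omega_++\sum_j\lambda_{m+j}\varepsilon_{m+j},\qquad 0\le s\le mn.$$
Each congruence $a_i\equiv b_j$ holds for at most one $s$, so some $\lambda'$ is typical. The difference $\lambda-\lambda'$ is a partition in the first $m$ coordinates. So $T(\lambda)$ is a summand of the tensor product of $T(\lambda')$ with modules $\bigwedge^iV$, $i\le m$. Hence it is a summand of $K\otimes V^{\otimes d}$. ∎

### Proof of B(3)

Let $T=K\otimes V^{\otimes d}$ and $E=\operatorname{End}_G(T)$. The summands $T(\lambda)$ correspond to the simple $E$-modules $D_\lambda$. By B(1), these are simple and pairwise nonisomorphic as $H_d$-modules. Applying a primitive idempotent of $E$ gives
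$$[\operatorname{Hom}_G(\Delta(\mu),T):D_\lambda]=\dim\operatorname{Hom}_G(\Delta(\mu),T(\lambda))=(T(\lambda):\Delta(\mu)).$$

The generalised $\mathbf i$-eigenspace of $(x_1,\dots,x_d)$ on $\operatorname{Hom}_G(\Delta(\mu),T)$ is $\operatorname{Hom}_G(\Delta(\mu),F_{\mathbf i}K)$. By (3.1), it is zero unless $\mu\in Y_d$. For $\mu\in Y_d$, its dimension is the number of standard $\mu$-tableaux with residue sequence $\mathbf i$.

So $\operatorname{Hom}_G(\Delta(\mu),T)$ and $S^\mu$ have the same formal character. The characters of simple $H_d$-modules are linearly independent (see (K2) and (K3) in §5). Hence the two modules have the same composition factors. ∎

## 4. From tilting modules to Kac modules: proof of Theorem B(4)

This section adapts Jantzen's method of bounded categories. Let $p\ge5h$. We use three known facts.

- **(a)** $L(\lambda+p\nu)\cong L(\lambda)\otimes L_0(\nu)^{[1]}$ for restricted $\lambda$ and $\nu\in X^+$ [Ku1].
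- **(b)** A $G_0$-module whose weights satisfy $\|\gamma\|\le p-h+1$ is semisimple, by the linkage principle [Ja, II.5.6, II.6].
- **(c)** Let $\nu$ be restricted and $Q=T_0(2(p-1)\rho_0+w_0\nu)$. Since $p\ge2h-2$, the module $Q$ has socle $L_0(\nu)$ and is projective over the Frobenius kernel of $G_0$ [Ja, II.11.11, II.E.9]. Each $Q\otimes\Delta_0(\xi)^{[1]}$ has a Weyl filtration. Indeed, $Q$ is a summand of the Steinberg module $\mathrm{St}$ tensored with a tilting module, and $\mathrm{St}\otimes\Delta_0(\xi)^{[1]}$ is a Weyl module [Ja, II.3.19].

Fix $\lambda\in X_1$. We first check that $\lambda^\flat$ is restricted. Write $\lambda^\flat=\nu_0+p\nu_1$ with $\nu_0$ restricted and $\nu_1$ dominant. Fact (a), applied to $GL(n|m)\cong G$, gives $L(\lambda)\cong L(\lambda')\otimes L_0(\nu_1)^{[1]}$ for some dominant $\lambda'$. Thus $\lambda=\lambda'+p\nu_1$, which forces $\nu_1\in\mathbb Z\omega_++\mathbb Z\omega_-$.

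Take $Q$ as in (c) with $\nu=\lambda^\flat$, and put $P=T(\hat\lambda)$. Then $P$ is a summand of $I(Q)$. So its weights have norm at most $2(p-1)(h-1)+2h\le2hp$.

Define a functor $\Phi$ from $G$-modules to $G_0$-modules by
$$\Phi(M)^{[1]}=(P^*\otimes M)^{\mathfrak g}.$$
It is exact, because $(I(Q)^*\otimes M)^{\mathfrak g}\cong\operatorname{Hom}_{\mathfrak g_0}(Q,M)$ is exact in $M$ by (c). Also
$$\Phi(M)^{G_0}=\operatorname{Hom}_G(P,M),\qquad \Phi(M\otimes N^{[1]})=\Phi(M)\otimes N .$$

**The head of $P$ is $L(\lambda)$.** If the weights of $M$ have norm at most $2hp$, then those of $\Phi(M)$ have norm at most $4h$. So $\Phi(M)$ is semisimple by (b). Hence $\operatorname{Hom}_G(P,-)$ is exact on the category of such $M$. Thus $P$ is an indecomposable projective object of that category and has a simple head.

We have $\Delta(\hat\lambda)^{\mathfrak g_{-1}}\cong\Delta_0(\hat\lambda-\beta)$. This module embeds in $Q$, so its socle is $L_0(\lambda^\flat)$. A simple $G$-module is determined by its $\mathfrak g_{-1}$-invariants. So every simple submodule of $\Delta(\hat\lambda)\subset P$ is isomorphic to $L(\lambda)$. Since $P^\tau\cong P$, the head of $P$ is $L(\lambda)$.

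**The functor $\Phi$ on simple modules.** For $\lambda'\in X_1$, the module $\Phi(L(\lambda'))$ is semisimple by the same norm estimate. By (a),
$$\operatorname{Hom}_{G_0}(L_0(\nu)^*,\Phi(L(\lambda')))=\operatorname{Hom}_G(P,L(\lambda'+p\nu)).$$
Hence $\Phi(L(\lambda'))$ is $k$ if $\lambda'=\lambda$ and is $0$ otherwise. By exactness and (a), every $G$-module $M$ satisfies
$$[M:L(\lambda+p\nu)]=[\Phi(M):L_0(\nu)]. \tag{4.1}$$

Apply this to $M=\nabla(\mu)$, which has the same composition factors as $\Delta(\mu)$.

**The first formula.** If $\|\mu\|\le p(p-3h)$, the weights of $\Phi(\nabla(\mu))$ have norm at most $(\|\mu\|+h+2hp)/p\le p-h+1$. This module is then semisimple, and
$$[\Delta(\mu):L(\lambda)]=\dim\operatorname{Hom}_G(P,\nabla(\mu))=(P:\Delta(\mu)).$$

**The second formula.** Let $\mu$ be arbitrary. The module $P\otimes\Delta_0(\xi)^{[1]}$ is a summand of $I(Q\otimes\Delta_0(\xi)^{[1]})$, so it has a $\Delta$-filtration by (c). Inflation gives an injection
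$$\operatorname{Ext}^1_{G_0}(\Delta_0(\xi),\Phi(\nabla(\mu)))\hookrightarrow\operatorname{Ext}^1_G(P\otimes\Delta_0(\xi)^{[1]},\nabla(\mu))=0 .$$
So $\Phi(\nabla(\mu))$ has a good filtration. The multiplicity of $\nabla_0(\xi)$ in it is
$$\dim\operatorname{Hom}_G(P\otimes\Delta_0(\xi)^{[1]},\nabla(\mu))=(P\otimes\Delta_0(\xi)^{[1]}:\Delta(\mu)).$$
By Brauer's formula for products of characters, this equals
$$\sum_{w\in W}\sum_\gamma\operatorname{sgn}(w)\dim\Delta_0(\xi)_\gamma\,(P:\Delta(w\cdot\mu-p\gamma)),$$
where nondominant weights contribute $0$. Substituting in (4.1) finishes the proof. ∎

## 5. A bound independent of $e$: proof of Theorem C

Cyclic quivers of different lengths are compared in [Mak, RW] by subdividing an edge. Here increasing and decreasing sequences of residues must be handled together, and we use a finiteness argument instead.

### Conventions

Identify the *colours* $\mathbb Z/e$ with $\{0,\dots,e-1\}$. Let $R(\alpha)$ be the KLR algebra over $\mathbb Z$, with the signs of [BK1] and generators $1_{\mathbf i},y_r,\psi_r$. The character of a module $M$ is $\sum_{\mathbf i}\dim(1_{\mathbf i}M)\,\mathbf i$. We say that $\mathbf i$ *occurs* in $M$ if $1_{\mathbf i}M\ne0$. We use the following facts.

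**(K1)** [KL, Ro] For any choice of reduced expressions, the elements $\psi_wy_1^{l_1}\cdots y_d^{l_d}1_{\mathbf i}$ form a basis of $R(\alpha)$. The algebra embeds in the skew group algebra of $\mathfrak S_d$ over $\bigoplus_{\mathbf i}\mathbb Q(y_1,\dots,y_d)1_{\mathbf i}$, with
$$\psi_r1_{\mathbf i}=\begin{cases}(y_r-y_{r+1})^{-1}(s_r-1)1_{\mathbf i}&\text{if } i_{r+1}=i_r,\\ s_r(y_{r+1}-y_r)1_{\mathbf i}&\text{if } i_{r+1}\equiv i_r+1,\\ s_r1_{\mathbf i}&\text{otherwise.}\end{cases}$$

**(K2)** [KL, BK2] Over any field, the simple $R^\Lambda(\alpha)$-modules are absolutely simple and have linearly independent characters.

**(K3)** [BK1] The algebra $R^\Lambda_{\mathbb C}(\alpha)$ is a block of the cyclotomic Hecke algebra at a primitive $e$-th root of unity $\zeta$. If $e=p$, then $R^\Lambda_k(\alpha)$ is a block of the degenerate cyclotomic Hecke algebra. These identifications match the $1_{\mathbf i}$ with the generalised eigenspace projections.

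**(K4)** [KK] If $\langle\Lambda-\alpha,\alpha_c^\vee\rangle<0$, then some word ending in $c$ occurs in every nonzero $R^\Lambda(\alpha)$-module over a field. Indeed, the module is a summand of the $c$-induction of its $c$-restriction.

A **run** is a word $(c,c+1,\dots,c')$ or its reverse, where $0\le c\le c'\le e-1$. The colours in a run are distinct.

### String modules

The following is the usual construction of an induced module with generic spectral parameters.

Fix at most $J$ runs of total content $\alpha$, called *strings*. Their letters are called *boxes*. A box has a colour and a *label*, the index of its string. A *shuffle* is an ordering of all the boxes that preserves the order within each string. Its *word* is its sequence of colours.

Consider the $\mathbb Q(z_1,\dots,z_J)$-space with a basis $\{g_t\}$ indexed by the shuffles. Let $1_{\mathbf i}$ project onto the shuffles with word $\mathbf i$. Let $y_rg_t=z_ag_t$, where $a$ is the label in position $r$. Suppose positions $r,r+1$ of $t$ have colours $c,c'$ and labels $a,b$, and let $t'$ be $t$ with these boxes exchanged. Put
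$$\psi_rg_t=\begin{cases}0&\text{if } a=b,\\ (g_t+g_{t'})/(z_b-z_a)&\text{if } a\ne b,\ c'=c,\\ (z_b-z_a)g_{t'}&\text{if } a\ne b,\ c'\equiv c+1,\\ g_{t'}&\text{otherwise.}\end{cases}\tag{5.1}$$

This defines an $R(\alpha)$-module. To see this, first allow all orderings of the boxes. Boxes of equal colour have different labels, so the formulas in (K1) define an action on their span. Exchanging two boxes of one string whose colours read $c,c+1$ produces the factor $0$. So the orderings in which every increasing string is in order span a submodule. Within it, those in which some decreasing string is out of order span a submodule. The quotient is (5.1).

Let $t_0$ be the concatenation of the strings, and let $w_t$ be the permutation taking $t_0$ to $t$. For any choice of reduced expressions, the vectors $\psi_{w_t}g_{t_0}$ form a $\mathbb Z[z]$-basis of $\widetilde M=\mathbb Z[z]R(\alpha)g_{t_0}$. They span by (K1). They are independent because $\psi_{w_t}g_{t_0}$ is a nonzero multiple of $g_t$ plus terms indexed by shorter permutations.

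The **string module** is $M=\widetilde M/(z_1,\dots,z_J)\widetilde M$. It is free over $\mathbb Z$, and its character is the sum of the words of all shuffles. The $y_r$ act nilpotently on it, so it factors through some cyclotomic quotient.

**Lemma 5.1.** *Under the hypotheses of Theorem C, put $J=2B\ell+B$. Every simple $R^\Lambda_{\mathbb Q}(\alpha)$-module $D$ is a composition factor of $M\otimes\mathbb Q$ for a string module $M$ with at most $J$ strings.*

*Proof.* By (K2) and (K3), $D\otimes\mathbb C$ occurs in a Specht module $S^\mu_{\mathbb C}$, where $\mu$ is an $\ell$-multipartition of content $\alpha$. Each diagonal of $\mu$ has at most $B$ boxes. So each component is the union of its first $B$ rows and the remainders of its first $B$ columns.

Filling these segments in that order, one component at a time, gives a standard tableau. Cut the segments wherever the residue passes between $e-1$ and $0$. There are at most $B$ such cuts, so we obtain at most $J$ runs. Take these as the strings.

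Now work over $\mathbb C(q)$ with cyclotomic parameters $q^{\kappa_j}$, where the $\kappa_j$ are widely separated integer lifts of the charges of $\Lambda$. The Specht module is then simple and has a seminormal basis [AK]. The vector of our tableau spans a one-dimensional module for the parabolic subalgebra of the affine Hecke algebra determined by the strings. So the Specht module is a quotient of the corresponding induced module.

Choose lattices over $\mathbb C[q]_{(q-\zeta)}$ and specialise $q$ to $\zeta$. The induced module acquires the character of $M$. Hence $\operatorname{ch}M-\operatorname{ch}S^\mu_{\mathbb C}$ is the character of a module. The lemma follows from (K2) and (K3), applied to a sufficiently large cyclotomic quotient. ∎

### Every module has a word with few runs

**Lemma 5.2.** *Suppose $\alpha$ is the total content of at most $J$ runs and $\Lambda$ has level $\ell$. In every nonzero $R^\Lambda(\alpha)$-module over a field there occurs a concatenation of at most*
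$$N=(2J+\ell+1)(2J+2J^2)$$
*runs.*

*Proof.* All coefficients of $\alpha$ are at most $J$. Cut $\{0,\dots,e-1\}$ into at most $2J+\ell+1$ intervals, so that on each the coefficient of $\alpha$ is constant and $\Lambda$ vanishes at interior points. Call these intervals *active*.

We construct the word from right to left. To *remove* $c$ means to pass to the sum of the word spaces ending in $c$, a module for $R^\Lambda(\alpha-\alpha_c)$. We do this only when that sum is nonzero. As long as letters remain, some colour $c$ can be removed.

If $c$ lies in no active interval, remove it and count it as one run.

If $c$ lies in an active interval $[u,v]$, remove $c$, then $c+1,\dots,v-1$, and then $c-1,\dots,u+1$. Consider any of these removals after the first. The colour $c'$ being removed is interior. One of its neighbours has the same current coefficient as $c'$, and the other has coefficient one less. So the pairing in (K4) is $-1$, and the removal is allowed.

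This step uses at most two runs and lowers each coefficient on $[u+1,v-1]$ by one. Replace the active interval $[u,v]$ by $[u+1,v-1]$.

Each original interval is treated at most $J$ times. This accounts for at most $2J$ runs and deactivates at most $2J$ colours. Each deactivated colour is later removed at most $J$ times. The bound follows. ∎

### Finitely many matrix rings

**Proposition 5.3.** *Fix $J$ and $N$. There is a finite list of subrings of integer matrix rings, independent of $e$, with the following property. Let $M$ be a string module with at most $J$ strings. Let $\epsilon$ be a sum of at most two distinct idempotents $1_{\mathbf i}$, where each $\mathbf i$ is a concatenation of at most $N$ runs. Then, in a suitable basis, the image of $\epsilon R(\alpha)\epsilon$ in $\operatorname{End}_{\mathbb Z}(\epsilon M)$ is on the list.*

*Proof.* Call a number or a matrix *bounded* if it lies in a finite set depending only on $J$ and $N$.

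**Step 1: a word with boundedly many runs has boundedly many shuffles.** Fix a shuffle and one run of its word. The boxes of a given string that lie in this run are consecutive in the string. Their successive colours differ by one, so they occupy consecutive positions in the run.

Thus the run splits into at most $J$ intervals with distinct labels. Call these intervals *pieces*. Each piece starts with the first unused box of its string, and the colour of that box determines its position in the run. So once the earlier runs are filled, the ordered list of labels determines the pieces. There are at most $(J+1)^J$ such lists per run.

**Step 2: crossing two runs.** Let $A$ and $A'$ be adjacent runs in a word, with $A$ on the left. Let $\Psi$ be a product of $\psi_r$'s that crosses each strand of $A$ once with each strand of $A'$. We claim that each matrix entry of $\Psi$ in the basis $\{g_t\}$ is zero or, up to sign, a product of at most $4J+2$ factors $(z_a-z_b)^{\pm1}$.

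Expand $\Psi g_t$ using (5.1). A choice between two terms arises only when two strands of the same colour cross. Each colour has at most two strands, which cross once. The boxes of that colour stay on those two strands throughout. So the final shuffle determines all the choices, and each matrix entry is a single product.

Suppose this product is nonzero. Attach to the colour $c$ the following factors, when they exist:

- the factor from the crossing of the two strands of colour $c$;
- the factor from the crossing of colour $c$ in $A$ with colour $c+1$ in $A'$.

All other factors equal $1$.

Suppose that $c$ occurs in both runs and that, for the initial shuffle $t$, it is not the largest colour of its piece in either run. Then the two boxes of colour $c$ and the two boxes of colour $c+1$ carry the same pair of distinct labels $\{a,b\}$. The first factor is $\pm(z_a-z_b)^{-1}$. The second is nonzero, so it is $\pm(z_a-z_b)$. The two cancel up to sign.

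Any other colour with an attached factor is the largest colour of a piece, or satisfies $c\notin A'$ and $c+1\in A'$ modulo $e$. There are at most $2J+1$ such colours. This proves the claim.

**Step 3: block permutations.** Suppose a word is cut into boundedly many runs, and $w$ permutes these runs as rigid blocks. Then $w$ has a reduced expression made of boundedly many crossings of adjacent blocks. All intermediate words have boundedly many runs. By Steps 1 and 2, the matrix of $\psi_w$ on this word space is bounded in the basis $\{g_t\}$.

If the word of $t$ has at most $N$ runs, this applies to $w_t$, with the pieces of $t$ as blocks. We use these reduced expressions to define the basis $\{\psi_{w_t}g_{t_0}\}$ of $\epsilon\widetilde M$. The transition matrix between this basis and $\{g_t\}$ is then bounded. It is invertible, so its inverse is bounded too.

**Step 4: generators.** By (K1), $\epsilon R(\alpha)\epsilon$ is generated by the elements $1_{\mathbf i}$, $y_r1_{\mathbf i}$ and $1_{\mathbf j}\psi_w1_{\mathbf i}$, where $\mathbf i,\mathbf j$ are among our words. We may choose a reduced expression for each pair $(w,\mathbf i)$. The first two kinds of generator have bounded matrices in the basis $\{g_t\}$.

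Suppose $w$ has at least $J$ descents inside one run of $\mathbf i$. Write $w=w'u$, where $u$ permutes that run, $w'$ is increasing on it, and the lengths add. Choose $\psi_w=\psi_{w'}\psi_u$. For each shuffle, one of these descents lies inside a piece. The colours in the run are distinct, so boxes follow their strands under $\psi_u$. Hence $\psi_u$ crosses two boxes with the same label and acts as zero.

Otherwise, cut each run of $\mathbf i$ at the descents of $w$. Cut again wherever the image under $w$ passes to a different run of $\mathbf j$. This gives at most $JN^2$ blocks. On each block, $w$ is increasing, preserves colours and maps into one run. So it sends adjacent positions to adjacent positions, and Step 3 applies.

Thus all generators have bounded matrices in the basis $\{g_t\}$. By Step 3, they also have bounded matrices in our $\mathbb Z[z]$-basis of $\epsilon\widetilde M$, where their entries are polynomials. Set $z=0$. The image of $\epsilon R(\alpha)\epsilon$ in $\operatorname{End}_{\mathbb Z}(\epsilon M)$ is then generated by a subset of a fixed finite set of integer matrices. There are finitely many such subsets. ∎

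### Proof of Theorem C

Take $J$ and $N$ from Lemmas 5.1 and 5.2. For each ring $\mathcal A\subset\operatorname{Mat}_r(\mathbb Z)$ on the list of Proposition 5.3, consider the finitely many absolutely simple composition factors of $\mathbb Q^r$.

Choose an $\mathcal A$-stable lattice in each. By Burnside's theorem, the image of $\mathcal A$ has finite index in the endomorphism ring of that lattice. Let $p_1$ exceed all these indices. For $p\ge p_1$ the chosen lattices have absolutely simple reductions. By the Brauer–Nesbitt theorem, so does every $\mathcal A$-stable lattice in these modules.

Let $D$ be a simple $R^\Lambda_{\mathbb Q}(\alpha)$-module. By Lemma 5.1, it is a subquotient of $M\otimes\mathbb Q$ for a string module $M$, and it inherits a lattice $D_{\mathbb Z}$. Suppose its reduction $\bar D$ to a field of characteristic $p\ge p_1$ has a proper nonzero submodule $D'$.

By Lemma 5.2, there are words $\mathbf i$ and $\mathbf j$ with at most $N$ runs that occur in $D'$ and $\bar D/D'$ respectively. Let $\epsilon=1_{\mathbf i}+1_{\mathbf j}$, or $\epsilon=1_{\mathbf i}$ if the words are equal. Then $\epsilon D'$ is a proper nonzero $\epsilon R(\alpha)\epsilon$-submodule of $\epsilon\bar D$.

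On the other hand, $\epsilon D$ is an absolutely simple composition factor of $\epsilon M\otimes\mathbb Q$, by (K2). Its reduction $\epsilon\bar D$ is simple by the choice of $p_1$. This is a contradiction. ∎

## 6. Proof of Theorem A

Put $C=(m+n)(2h+2)$ and
$$p_0=\max\{5h,\ mn+1,\ p_1(2,\,C+m+n)\}.$$
Let $p\ge p_0$ and $\lambda\in X_1$. Since $\|\hat\lambda\|\le2hp$, the definition of $X_1$ shows that $\hat\lambda\in Y_d$ for some $d\le Cp$. By Theorem B(2), $T(\hat\lambda)$ is a summand of $K\otimes V^{\otimes d}$.

Take $e=p$ and $\Lambda=\Lambda_{n+1}+\Lambda_{-m}$. Each $\mu\in Y_d$ is a union of $m$ rows and $n$ columns. So it contains each residue at most $d/p+m+n\le C+m+n$ times.

By Theorem C, every composition factor of $S^\mu_{\mathbb C}$ has the character of a simple $H_d$-module. Specht characters do not depend on the field. By (K2) and (K3), the decomposition numbers of $S^\mu_{\mathbb C}$ and $S^\mu$ therefore agree for all $\mu\in Y_d$, when simple modules are matched by their characters.

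Ariki's theorem [Ar] concerns the action of $\mathbf B$ on the empty bipartition $\varnothing$ in Fock space. It gives a bijection $b\leftrightarrow D$ between the $b\in\mathbf B$ of degree $d$ with $b\varnothing\neq0$ and the simple modules of the complex cyclotomic Hecke algebra, such that
$$b\varnothing=\sum_\mu[S^\mu_{\mathbb C}:D]\,\mu .$$

Project this identity to $\mathcal E$ and apply Theorem B(3). The $b\in\mathbf B$ of degree $d$ with $bv_\chi\ne0$ are then in bijection with the indecomposable summands $T(\kappa)$ of $K\otimes V^{\otimes d}$, and
$$bv_\chi=\sum_\mu(T(\kappa):\Delta(\mu))\,v_\mu .$$
The right side is $v_\kappa$ plus lower terms. So exactly one $b$ has leading term $v_{\hat\lambda}$, and for this $b$ we have $u_{\mu,\lambda}=(T(\hat\lambda):\Delta(\mu))$. Theorem B(4) now gives both formulas. ∎
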